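\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fb}{\mathfrak{b}}
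\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\IO}{\mathrm{I}\Omega}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title[Bernstein-Sato polynomials and Hodge theory]{Bernstein-Sato polynomials and the Hodge theory of singular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bernstein-Sato polynomials and Bernstein's inequality are available for only a few classes of singular rings. We show that there is a Hodge-theoretic reason for this. Suppose that one nonzero function vanishing on the singular locus of a normal complex affine variety has a nonzero Bernstein-Sato polynomial. We prove that the local intersection cohomology of the variety then vanishes in odd degrees and has type $(i,i)$ in degree $2i$, and that the cohomology of every link is of Tate type. In particular, if the coordinate ring of a smooth projective variety is a normal Bernstein algebra, or a direct summand of a regular ring, then all of the off-diagonal Hodge numbers of the variety are zero.
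\end{abstract}

\maketitle

\section{Introduction}

It is natural to ask which singular varieties support a theory of $D$-modules resembling the one on a smooth variety. In this introduction, $R$ is a normal domain of finite type over $\C$, $X=\Spec(R)$, and $D_R$ is Grothendieck's ring of $\C$-linear differential operators on $R$.

An element $f\in R$ has a nonzero \textit{Bernstein-Sato polynomial} if
\[ P(s)\cdot f^{s+1}=b(s)f^s \]
for some $P(s)\in D_R[s]$ and some nonzero $b(s)\in\C[s]$. Every nonzero element has one when $R$ is smooth, and, by a theorem of \`Alvarez Montaner, Huneke, and N\'u\~nez-Betancourt \cite{AHN}, when $R$ is a direct summand of a polynomial ring.

The same is true for the \textit{Bernstein algebras} of \cite{AHJNTW}. These are graded rings for which a quantitative form of simplicity of $D_R$ yields \textit{Bernstein's inequality}, the lower bound $\dim(R)$ for the dimension of a nonzero $D_R$-module. Invariant rings of finite groups are examples. Jeffries and Lieberman \cite{JL} showed that a single two-sided functional equation without nonnegative integer roots, for an element $f$ with $R_f$ regular, makes a graded ring a Bernstein algebra, and they found such an equation on the cone over $\PP^a\times\PP^b$. Hsu \cite{Hsu} has since established Bernstein's inequality on a family of cones over flag varieties.

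All of these examples come from linear algebra and representation theory. Our main result gives a reason for this: one functional equation, even a one-sided one with arbitrary roots, severely restricts the topology of $X$. Write $\IH^m_x(X)$ for the local intersection cohomology at a point $x$, and call a mixed Hodge structure \textit{Tate} if its Hodge numbers $h^{i,j}$ vanish for $i\neq j$.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro}
Suppose that some nonzero $f\in R$ with $R_f$ regular has a nonzero Bernstein-Sato polynomial. Then the following hold for every closed point $x\in X$.
\begin{enumerate}
\item $\IH^m_x(X)$ is zero for $m$ odd, and is a sum of copies of $\Q(-m/2)$ for $m$ even.
\item The mixed Hodge structure on $H^m_{\{x\}}(X,\Q)$ is Tate for all $m$.
\end{enumerate}
\end{theorem}

For graded rings this is a statement about projective varieties.

\begin{theorem}[Corollaries~\ref{cor:graded} and~\ref{cor:classes}]\label{thm:intro2}
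Let $R$ be $\N$-graded with $R_0=\C$, and let $Z=\Proj(R)$. Suppose that $R$ is a Bernstein algebra, or a direct summand of a regular ring. Then $\IH^*(Z)$ vanishes in odd degrees, and both $\IH^*(Z)$ and $H^*(Z,\Q)$ are Tate. If $Z$ is smooth, then
\[ H^j(Z,\Omega^i_Z)=0\qquad\text{for all } i\neq j.\]
\end{theorem}

For direct summands, the case $i=0$ of the last display follows from the theorems of Hochster and Roberts \cite{HR} and Boutot \cite{Boutot}. Theorem~\ref{thm:intro2} extends it from the edge of the Hodge diamond to the whole diamond. Vanishing of odd intersection cohomology is familiar for toric varieties \cite{Fieseler} and for quotients by reductive groups \cite{Kirwan}, where it is deduced from the group action. No group is present here.

The obstructions known previously are of a different nature. Zhuang \cite{Zhuang} proved that direct summands of regular rings are of klt type; see \cite{Kim} for the related problem when $R$ is a simple $D_R$-module. Mallory \cite{Mallory1,Mallory2} excluded several cones by showing that the tangent bundle of the base is not big. Example~\ref{ex:fano} is a cone that passes both of these tests and is excluded by Theorem~\ref{thm:intro}. The converse of Theorem~\ref{thm:intro} is false (Example~\ref{ex:cubic}), and we do not treat nonnormal rings.

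The proof passes through the affine closure $Y$ of the cotangent bundle of the regular locus of $X$. In Sections~\ref{sec:val} and~\ref{sec:fg} we deduce from the functional equation that $Y$ is a symplectic variety. A functional equation need not say anything about principal symbols, so we reduce it modulo $p$, as is done for other purposes in \cite{MTW,JL}. There, by \cite{BMR}, every operator has a characteristic polynomial whose coefficients are symbols. The final passage to finite generation is in the spirit of the work of Fu and Liu on cotangent bundles whose projectivizations are of Fano type (see \cite{FL1,FL2}).

In Section~\ref{sec:symp} we prove the vanishing theorem that we need on $Y$. It uses Kaledin's idea of multiplying by powers of the symplectic form, by which he showed that the fibers of a symplectic resolution have Tate cohomology \cite{Kaledin}. Our $Y$ need not have such a resolution, so we work with its intersection complex. Symplectic symmetries of this complex were studied by Tighe \cite{Tighe} and, in the presence of local symplectic resolutions, by Xin \cite{Xin}. In Section~\ref{sec:main} we return from $Y$ to $X$ by contracting the cotangent fibers.

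The following notation is used in several sections.

\medskip
\begin{tabular}{lll}
$U$, $n$ & regular locus and dimension of $X$ & Notation~\ref{not:main}\\
$\cS$, $\cS_\ell$ & ring of symbols, symbols of degree $\ell$ & Definition~\ref{def:symbols}\\
$\eta$, $\omega$, $\vol$ & Liouville, symplectic, and volume forms & Definition~\ref{def:symbols}\\
$A(w)$ & log discrepancy of a valuation & Definition~\ref{def:A}\\
$R_k$, $\cS_k$, $\cD_k$ & rings in characteristic $p$ & Subsection~\ref{ssec:modp}\\
$\IC_W$, $\IH^m_x(W)$ & intersection complex and its stalks & Subsection~\ref{ssec:IC}\\
$\IO^i_W$ & intersection complex of $i$-forms & Subsection~\ref{ssec:IC}\\
$f$, $P(s)$, $b(s)$, $d$ & the functional equation, $d=\deg b$ & Notation~\ref{not:BS}
\end{tabular}

\section{Background}

\subsection{Differential operators and symbols}

\begin{notation}\label{not:main}
Throughout, $R$ is a normal domain of finite type over $\C$ of dimension $n\geq 1$, $X=\Spec(R)$, and $U$ is the regular locus of $X$. Thus $R=\cO(U)$.
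\end{notation}

We regard a functional equation $P(s)\cdot f^{s+1}=b(s)f^s$ as an identity in the module $R_f[s]f^s$. It holds if and only if it holds after replacing $s$ by every sufficiently large integer.

\begin{definition}\label{def:symbols}
The \textit{ring of symbols} of $R$ is the graded normal domain
\[ \cS=\cO(T^*U)=\bigoplus_{\ell\geq0}\cS_\ell,\qquad \cS_\ell=H^0(U,\Sym^\ell T_U)=\Hom_R(\Sym^\ell\Omega_R,R).\]
In \'etale coordinates $x_1,\dots,x_n$ with dual fiber coordinates $\xi_1,\dots,\xi_n$, the \textit{Liouville form} on $T^*U$ is $\eta=\sum\xi_i\,dx_i$. We set $\omega=d\eta$ and $\vol=\omega^n/n!$.
\end{definition}

The ring $\cS$ need not be finitely generated. Its Poisson bracket satisfies
\begin{equation}\label{eq:bracket}
\{g,h\}\,\vol=\pm\frac{1}{(n-1)!}\,dg\wedge dh\wedge\omega^{n-1}.
\end{equation}

\begin{definition}\label{def:A}
A \textit{divisorial valuation} on $T^*U$ is a valuation $w=c\cdot\ord_G$ of its function field, where $c\in\Q_{>0}$ and $G$ is a prime divisor on a smooth variety birational to $T^*U$. Its \textit{log discrepancy} is $A(w)=c\,(1+\ord_G(\vol))$.
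\end{definition}

We do not require $w$ to have a center on $T^*U$, so $A(w)$ may be negative.

\subsection{Reduction modulo $p$}\label{ssec:modp}

Any finite collection of varieties, divisors, functions, forms, and differential operators, together with finitely many identities among them, is defined over a finitely generated $\Z$-subalgebra of $\C$. We write $X_k$, $R_k$, $U_k$ for the fibers over a closed point with finite residue field $k$ of characteristic $p$. A statement holds \textit{for general $k$} if it holds at all closed points of a dense open subset of the base. For general $k$, the variety $X_k$ is geometrically integral and normal, $U_k$ is smooth with complement of codimension at least two, and $p$ exceeds any prescribed bound.

Set $\cS_k=\cO(T^*U_k)=\bigoplus_\ell\cS_{k,\ell}$. This ring may contain symbols that do not lift to characteristic zero. However, for each \emph{fixed} $\ell$ and general $k$, generic freeness shows that the reductions of a generating set of the $R$-module $\cS_\ell$ generate $\cS_{k,\ell}$. A divisorial valuation $w$ has a reduction $w_k$, obtained by reducing its divisor, and $w_k(h)=w(h)$ for each fixed rational function $h$ and general $k$.

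Let $\cD$ be the sheaf of crystalline differential operators on $U_k$, and let $\cD_k=H^0(U_k,\cD)$. The ring $\cD_k$ acts on $R_k$, and each fixed element of $D_R$ has a reduction in $\cD_k$ for general $k$.

\begin{theorem}[{\cite[Lemma~1.3.2 and Theorem~2.2.3]{BMR}}]\label{thm:azumaya}
The rules $\psi(g)=g^p$ for functions and $\psi(\theta)=\theta^p-\theta^{[p]}$ for vector fields define a ring isomorphism $\psi$ from $\Sym T_{U_k}$ onto the center of $\cD$. Via $\psi$, the sheaf $\cD$ is an Azumaya algebra of rank $p^{2n}$ on $T^*U_k$.
\end{theorem}

Thus each $a\in\cD_k$ is a root of its reduced characteristic polynomial, which is monic of degree $p^n$ with coefficients in $\cS_k$, and $a$ has a reduced trace $\Trd(a)\in\cS_k$. The same holds for $\cD_k[s]$ over $\cS_k[s]$. The field $K=\Frac(R_k)$ is a $\cD_k$-module of dimension $p^n$ over $K^p$, and it splits $\cD$ at the generic point of the zero section. Hence, if $\Trd(a)_0\in R_k$ denotes the component of degree zero,
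\begin{equation}\label{eq:trace}
\operatorname{trace}_{K^p}(a\colon K\to K)=\big(\Trd(a)_0\big)^p.
\end{equation}

\begin{lemma}\label{lem:schmid}
Let $k'$ be a finite extension of $k$, and let $y$ be a $k'((\tau))$-point of $T^*U_k$. If the central simple algebra $y^*\cD$ is split, then $\Tr_{k'/\F_p}\Res(y^*\eta)=0$.
\end{lemma}
\begin{proof}
Choose \'etale coordinates with $x_i(y)\neq0$ for all $i$. Then $y^*\cD$ is the tensor product over $i$ of the cyclic algebras generated by $x_i$ and $e_i=x_i\partial_i$, which satisfy
\[ e_i^p-e_i=x_i(y)\xi_i(y),\qquad x_i^p=x_i(y),\qquad x_i^{-1}e_ix_i=e_i+1.\]
By Schmid's formula \cite[Chapter~XIV, \S5]{Serre}, the $i$th factor has invariant $\frac1p\Tr_{k'/\F_p}\Res\big(\xi_i(y)\,dx_i(y)\big)$ in $\Q/\Z$, up to a universal sign. The lemma follows by summing over $i$.
\end{proof}

\subsection{Intersection cohomology}\label{ssec:IC}

Let $W$ be a complex variety of dimension $N$. We write $\IC_W$ for its intersection complex, a pure Hodge module of weight $N$. For a closed point $\iota_x\colon\{x\}\to W$ we set $\IH^m_x(W)=H^{m-N}(\iota_x^*\IC_W)$. This mixed Hodge structure has weights at most $m$, and it vanishes for $m\geq N$ when $N>0$. Put
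\[ \IO^i_W=\gr^F_{-i}\DR(\IC_W)[i-N]\in D^b_{\mathrm{coh}}(W).\]
We use the following facts from Saito's theory \cite{Saito1,Saito2}; see \cite[Sections~4 and~8]{KS} for an account of the first four.

\begin{enumerate}
\item[(H1)] The complex $\IO^i_W$ restricts to $\Omega^i$ on the regular locus. It vanishes unless $0\leq i\leq N$, and $\cH^j(\IO^i_W)=0$ for $i+j>N$.
\item[(H2)] There is an isomorphism $R\cH om(\IO^i_W,\omega_W^\bullet)\cong\IO_W^{N-i}[N]$.
\item[(H3)] If $\mu\colon\widetilde W\to W$ is a projective resolution, then $\IO^i_W$ is a direct summand of $R\mu_*\Omega^i_{\widetilde W}$.
\item[(H4)] Embed $W$ in a smooth variety. Suppose that a smooth hypersurface $\{g=0\}$ is noncharacteristic for $\IC_W$ and cuts out a variety $W'\subset W$ with $\IC_W|_{W'}[-1]=\IC_{W'}$. Then there is an exact triangle
\[ \IO^{i-1}_{W'}\to\IO^i_W\otimes^L\cO_{W'}\to\IO^i_{W'}\xrightarrow{+1}.\]
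\item[(H5)] The Hodge filtration on the stalk at $x$ of the analytic de Rham complex gives a convergent spectral sequence
\[ E_1^{i,j}=\cH^j(\IO^i_W)^{\mathrm{an}}_x\ \Longrightarrow\ \IH^{i+j}_x(W)\otimes\C.\]
The $i$th step of the induced filtration on the abutment is contained in the $i$th step $F^i$ of its Hodge filtration. Indeed, $\IC_W\to\iota_{x*}\iota_x^*\IC_W$ induces a filtered morphism of de Rham complexes.
\end{enumerate}

Tate mixed Hodge structures are closed under subquotients, extensions, duals, and Tate twists. We say that a complex $\cM$ of mixed Hodge modules has \textit{Tate stalks} if every $H^m(\iota_x^*\cM)$ is Tate, and \textit{Tate costalks} if every $H^m(\iota_x^!\cM)$ is Tate.

\begin{lemma}\label{lem:contraction}
Let $S$ be a finitely generated $\N$-graded $\C$-algebra, and let $z\colon\Spec(S_0)\to\Spec(S)$ be the inclusion of the fixed locus of $\C^*$. Let $\cM$ be a pure Hodge module on $\Spec(S)$ whose cohomology sheaves are locally constant along the orbits. Then $z^*\cM$ is a direct sum of shifts of pure Hodge modules with strict support.
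\end{lemma}
\begin{proof}
Let $\pi$ be the projection to $\Spec(S_0)$. The natural map $\pi_*\cM\to z^*\cM$ is an isomorphism by the contraction principle \cite{Braden,DG}. Since $\pi_*$ preserves lower bounds on weights and $z^*$ preserves upper bounds, this complex is pure. Pure complexes decompose as stated \cite[Section~4.5]{Saito2}.
\end{proof}

\subsection{Symplectic varieties}

A \textit{symplectic variety} \cite{Beauville} is a normal variety with a symplectic form on its regular locus that extends to a regular form on a resolution. By \cite{Namikawa}, a normal variety with a symplectic form on its regular locus is a symplectic variety if and only if it has rational singularities. This holds in particular if it has canonical singularities. The Poisson bracket of the regular locus extends to the whole variety by normality.

\begin{theorem}[{\cite[Theorem~2.3]{Kaledin}}]\label{thm:kaledin}
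A symplectic variety has a canonical finite stratification by smooth connected Poisson subvarieties on which the bracket is nondegenerate. The normalization of the closure of each stratum is a symplectic variety.
\end{theorem}

\section{Log discrepancies from one Bernstein-Sato polynomial}\label{sec:val}

\begin{notation}\label{not:BS}
In this section and the next, $f\in R$ is a nonzero element with $R_f$ regular, and $P(s)\cdot f^{s+1}=b(s)f^s$ is a functional equation in which $b$ is monic of degree $d\geq1$.
\end{notation}

Our goal is the inequality $d\cdot A(w)\geq w(f)$ for divisorial valuations that are nonnegative on $\cS$. We first show that the extra symbols in characteristic $p$ have only small poles along such a valuation. The use of the Frobenius trace to bound degrees follows a familiar pattern; compare \cite{Mustata}.

\begin{lemma}\label{lem:descent}
Let $w$ be a divisorial valuation on $T^*U$ that is nonnegative on $\cS$, and let $\delta>0$. For general $k$, we have $w_k(\sigma)\geq-\delta\ell$ for all $\ell\geq 0$ and all $\sigma\in\cS_{k,\ell}$.
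\end{lemma}
\begin{proof}
Choose algebraically independent homogeneous elements $z_1,\dots,z_{2n}\in\cS$, and write $dz=dz_1\wedge\dots\wedge dz_{2n}=J\,\vol$. Then $J\in\cS$ is nonzero and homogeneous. Fix an integer $m>w(J)/\delta$. For general $k$, the $z_i$ form a $p$-basis of the function field of $T^*U_k$, we have $w_k(z_i)\geq0$ and $w_k(J)=w(J)$, and $w_k$ is nonnegative on $\cS_{k,\ell}$ for all $\ell\leq m+\deg J$.

Suppose that $\sigma\in\cS_{k,\ell}$ has $w_k(\sigma)<-\delta\ell$; then $\ell>0$. For a power $q$ of $p$, let $r=\lfloor qm/\ell\rfloor$ and expand
\[ \sigma^r=\sum_{I\in\{0,\dots,q-1\}^{2n}}c_I^q\,z^I.\]
Each nonzero $c_I$ is a homogeneous rational function of degree at most $r\ell/q\leq m$. The iterated Cartier operator sends the form $\sigma^r(z_1\cdots z_{2n})^{q-1}z^{-I}dz$ to $c_I\,dz=Jc_I\,\vol$. It preserves regular top forms on the smooth variety $T^*U_k$, so $Jc_I\in\cS_k$. As $Jc_I$ has degree at most $m+\deg J$, we get $w_k(c_I)\geq-w(J)$ for all $I$. Hence $r\,w_k(\sigma)\geq-q\,w(J)$. Dividing by $q$ and letting $q\to\infty$ gives $m\,w_k(\sigma)/\ell\geq-w(J)>-m\delta$, a contradiction.
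\end{proof}

The functional equation produces large simple modules modulo $p$, and hence nonzero traces.

\begin{lemma}\label{lem:trace}
For general $k$ and every closed point $x\in X_k$, there is some $a\in\cD_k$ such that $\Trd(a)_0$ does not vanish at $x$.
\end{lemma}
\begin{proof}
\textbf{Step 1:} We fix some operators in characteristic zero.

Choose algebraically independent $x_1,\dots,x_n\in R$ and a nonzero $g\in R$ such that each $\theta_i=g\,\partial_i$ is a derivation of $R$, where $\partial_i=\partial/\partial x_i$. Set
\[ T_i(s,t)=f^{t+1}g^{s+2}\,\partial_i\,f^{-t}g^{-s}=fg\,\theta_i-sf\,\theta_i(g)-tg\,\theta_i(f)\in D_R[s,t].\]
Since $R_f$ is smooth, there is a functional equation $Q(s)\cdot g^{s+1}=c(s)g^s$ with $Q(s)\in D_{R_f}[s]$, where $c$ is monic and has only negative rational roots \cite{Kashiwara}. The operator $f^tQ(s)f^{-t}$ lies in $D_{R_f}[s,t]$, and $D_{R_f}=R_f\otimes_RD_R$. Thus there is $e\in\N$ with
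\[ Q(s,t):=f^{t+e}Q(s)f^{-t}\in D_R[s,t].\]

\textbf{Step 2:} There is $\gamma>0$ with the following property for general $k$. For some $j_0\in\N$ and each $I\in\N^n$ with $|I|\leq\gamma p$, there is an operator $\Theta_I\in\cD_k$ that sends $x^If^{j_0}$ to $f^{j_0}$ and kills $x^{I'}f^{j_0}$ for all $I'\neq I$ with $|I'|\leq|I|$.

The reduction of $b$ has at most $d$ roots in $\F_p$. So there is $j_0\in\N$, depending on $k$, with $b(j)\neq0$ in $k$ for $j_0\leq j<j_0+p/d-1$. Let $r=|I|$. A product of $r$ specializations of the operators $T_i$ sends $hf^{j_0}$ to $f^{j_0+r}g^{2r}\partial^I(h)$ for every polynomial $h$ in $x_1,\dots,x_n$. This kills the required elements $x^{I'}f^{j_0}$, and sends $x^If^{j_0}$ to $I!\,f^{j_0+r}g^{2r}$. Applying $2r$ specializations of $Q(s,t)$ and then $(2e+1)r$ specializations of $P(s)$, we obtain
\[ I!\cdot\prod_{j=0}^{2r-1}c(j)\cdot\prod_{j=0}^{(2e+1)r-1}b(j_0+j)\cdot f^{j_0}.\]
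Up to a fixed rational factor, $c(j)$ is a product of terms $uj+u'$ with fixed positive integers $u,u'$. Thus, if $\gamma$ is small in terms of $c$, $d$, and $e$, the coefficient above is nonzero in $k$ whenever $r\leq\gamma p$ and $p$ is large. Dividing by it gives $\Theta_I$.

\textbf{Step 3:} We find $a$.

Let $V\subset K=\Frac(R_k)$ be a discrete valuation ring dominating the local ring at $x$. Let $\kappa$ be an algebraic closure of the residue field of $V^p$. The $V^p$-span $\Lambda$ of $\cD_k\cdot f^{j_0}$ lies in the finitely generated $V^p$-module $V^pR_k$ and contains $R_kf^{j_0}$. So $\Lambda$ is a $\cD_k$-stable lattice of rank $p^n$ in $K$.

The module $\Lambda\otimes_{V^p}\kappa$ is generated by $f^{j_0}$ over the $\kappa$-algebra spanned by $\cD_k$. Let $L$ be a simple quotient. The image of $f^{j_0}$ in $L$ is nonzero. By Step~2, the images of the elements $x^If^{j_0}$ with $|I|\leq\gamma p$ are linearly independent: given a relation, apply $\Theta_I$ for a term of largest degree. Hence
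\[ \dim_\kappa L\geq(\gamma p)^n/n!>p^{n-1}\]
for large $p$. The multiplicity of $L$ in $\Lambda\otimes\kappa$ therefore lies strictly between $0$ and $p$. The trace functions of nonisomorphic simple modules over an algebraically closed field are linearly independent, so some $a\in\cD_k$ has nonzero trace on $\Lambda\otimes\kappa$. By \eqref{eq:trace}, $\Trd(a)_0$ is a unit of $V$, and so does not vanish at $x$.
\end{proof}

\begin{proposition}\label{prop:log}
If $\ord_G$ is nonnegative on $\cS$, then $\eta$ has at most a logarithmic pole at the generic point of $G$.
\end{proposition}
\begin{proof}
Take a smooth affine variety $M$ with \'etale coordinates $z_1,\dots,z_{2n}$ such that $G=\{z_1=0\}$ and $M\smallsetminus G$ is an open subset of $T^*U$. If the statement fails, then after shrinking $M$ we have
\[ \eta=z_1^{-e}\Big(a_1\frac{dz_1}{z_1}+\sum_{i\geq2}a_i\,dz_i\Big)\]
with $e\geq1$, where the functions $a_i\in\cO(M)$ do not all vanish on $G$. Fix a general $k$ for which Lemma~\ref{lem:trace} holds and Lemma~\ref{lem:descent} holds with $\delta=1/4$.

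Consider an arc $y$ through a general closed point $o\in G_k$, given by $z_1=\tau^2$ and $z_i=z_i(o)+\epsilon_i\tau$ for $i\geq2$. If $a_1$ does not vanish on $G$, then $y^*\eta$ has a pole of order $2e+1$. If $a_1$ vanishes on $G$, then $a_1(y)$ is divisible by $\tau^2$, and $y^*\eta$ has a pole of order $2e$ for suitable $\epsilon_i$. In either case we obtain a point $y$ of $T^*U_k$ over a Laurent series field such that $y^*\eta$ has a pole of order $r\geq2$.

An element $\sigma\in\cS_{k,\ell}$ is regular on $M_k\smallsetminus G_k$ and has order at least $-\ell/4$ along $G_k$, so
\begin{equation}\label{eq:arc}
\ord_\tau\sigma(y)\geq-\ell/2.
\end{equation}
In particular, $y$ specializes to a point $x$ of $X_k$. Take $a\in\cD_k$ as in Lemma~\ref{lem:trace} for this point. Let $\chi(T)\in\cS_k[T]$ be its reduced characteristic polynomial, and let $\chi_x(T)$ be obtained from $\chi$ by discarding the symbols of positive degree and evaluating at $x$. Choose a finite field $k'$ over which $y$ is defined and $\chi_x=\prod_j(T-c_j)^{m_j}$ with distinct $c_j\in k'$. Since $\sum_jm_jc_j\neq0$, some $m_j$ is prime to $p$.

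Now rescale the covector $y$ by $u\tau^{r-1}$, where $u\in k'$, to get a point $y'$. Then $y'^*\eta=u\tau^{r-1}y^*\eta$, so we can choose $u$ with $\Tr_{k'/\F_p}\Res(y'^*\eta)\neq0$. By Lemma~\ref{lem:schmid}, the algebra $y'^*\cD$ is not split.

On the other hand, \eqref{eq:arc} gives $\ord_\tau\sigma(y')\geq\ell/2$ for all $\sigma\in\cS_{k,\ell}$. So the value of $\chi$ at $y'$ lies in $k'[[\tau]][T]$ and reduces to $\chi_x$. By Hensel's lemma it has a factor of degree $m_j$ that is coprime to its cofactor. This yields an idempotent of reduced rank $m_j$ in $y'^*\cD$. The index of $y'^*\cD$ then divides both $m_j$ and $p^n$, so the algebra is split. This is a contradiction.
\end{proof}

The last step uses the functional equation a second time. It is an analogue in characteristic $p$ of Kashiwara's study of the covectors $s\,df/f$ in \cite{Kashiwara}.

\begin{theorem}\label{thm:gap}
If $w$ is a divisorial valuation on $T^*U$ that is nonnegative on $\cS$, then $A(w)>0$ and $d\cdot A(w)\geq w(f)$.
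\end{theorem}
\begin{proof}
If $w(f)=0$, then $w$ has a center on the smooth variety $\Spec(\cS_f)=T^*\Spec(R_f)$, so $A(w)>0$. Assume from now on that $w(f)>0$, and set $\varrho=\max\{A(w),0\}$. It suffices to prove that $d\varrho\geq w(f)$.

\textbf{Step 1:} We bound the poles of symbols in logarithmic coordinates.

By Proposition~\ref{prop:log}, the form $\omega=d\eta$ is logarithmic along the divisor of $w$. So is $dg/g$ for every nonzero rational function $g$. Thus \eqref{eq:bracket} gives
\begin{equation}\label{eq:wbracket}
w(\{g,h\})\geq w(g)+w(h)-\varrho.
\end{equation}
The restriction $v$ of $w$ to $\Frac(R)$ is nontrivial, and hence divisorial \cite[Lemma~4.1]{BHJ}. Choose \'etale coordinates $x_1,\dots,x_n$ at the generic point of its divisor, with $x_1$ a uniformizer and $x_2,\dots,x_n$ units. Write $\sigma\in\cS_\ell$ as
\[ \sigma=\sum_{|I|=\ell}c_I\,x^I\xi^I,\qquad c_I\in\Frac(R).\]
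Bracketing $\sigma$ with each $x_i$ exactly $I_i$ times gives $\pm I!\,c_Ix^I$. By \eqref{eq:wbracket}, we get $v(c_I)\geq-\varrho\ell$.

This says that the monomial extension of $v$ assigning the value $\varrho$ to each $x_i\xi_i$ is nonnegative on $\cS$. This extension is divisorial, so Lemma~\ref{lem:descent} applies to it. Fix a rational $\delta>0$. For general $k$, the coefficients of every $\sigma\in\cS_{k,\ell}$ satisfy $v_k(c_I)\geq-(\varrho+\delta)\ell$. Since $v_k(x_i\partial_i(f)/f)\geq0$ for each $i$, we obtain
\begin{equation}\label{eq:dlog}
v_k\big(\sigma(df/f)\big)\geq-(\varrho+\delta)\ell\qquad\text{for all }\sigma\in\cS_{k,\ell}.
\end{equation}

\textbf{Step 2:} We compute an eigenvalue.

Extend $v_k$ to an algebraic closure $\overline K$ of $K=\Frac(R_k)$. Choose $\rho,\lambda\in\overline K$ with $v_k(\rho)=\varrho+\delta$ and $\lambda^p-\lambda=\rho^p$; then $v_k(\lambda)\geq0$. Consider the $\overline K$-vector space
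\[ N=(K\otimes_{K^p}\overline K)\,f^\lambda.\]
It is a module over $\cD_k[s]$ on which $s$ acts as the scalar $\lambda$, and on which a vector field $\theta$ acts by
\[ \theta\cdot(h\otimes1)f^\lambda=\Big(\theta(h)\otimes1+\frac{h\,\theta(f)}{f}\otimes\lambda\Big)f^\lambda.\]
The central element $\psi(\theta)$ acts as the $p$-curvature $(\lambda^p-\lambda)(\theta(f)/f)^p$. Hence, for $\sigma\in\cS_k$, the element $\psi(\sigma)$ acts as the scalar $\sigma(\rho\,df/f)^p$, which has nonnegative value by \eqref{eq:dlog}. Every element of $\cD_k[s]$ is integral over $\psi(\cS_k)[s]$, so all of its eigenvalues on $N$ have nonnegative value.

Apply this to $P(s)P(s+1)\cdots P(s+p-1)$. This operator sends $f^pf^\lambda$ to $\prod_{j=0}^{p-1}b(\lambda+j)\,f^\lambda$, and $f^p$ acts on $N$ as a scalar. So $f^\lambda$ is an eigenvector with eigenvalue
\[ f^{-p}\prod_{j=0}^{p-1}b(\lambda+j)=f^{-p}\prod_{\beta}\big(\rho^p-\beta^p+\beta\big),\]
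where $\beta\in\overline k$ runs over the $d$ roots of $b$. Each factor $\rho^p-\beta^p+\beta$ has value $0$ or $p(\varrho+\delta)$. Therefore $d(\varrho+\delta)\geq v_k(f)=w(f)$. Since $\delta$ was arbitrary, the theorem follows.
\end{proof}

\section{The spectrum of the ring of symbols}\label{sec:fg}

\begin{theorem}\label{thm:symplectic}
In the setting of Notation~\ref{not:BS}, the $\C$-algebra $\cS$ is finitely generated and $Y=\Spec(\cS)$ is a symplectic variety. The preimage of $U$ in $Y$ is $T^*U$.
\end{theorem}
\begin{proof}
The statement is clear if $X$ is smooth, so we may assume that $n\geq2$.

\textbf{Step 1:} We realize $\cS$ as a section ring.

Let $\mu\colon\widetilde X\to X$ be a projective resolution that is an isomorphism over $U$ and for which the preimage of $X\smallsetminus U$ is a divisor. Choose an effective divisor $E$ with this support such that the image of $\mu^*\Omega_X$ contains $\Omega_{\widetilde X}(-E)$. Every $\sigma\in\cS_\ell$ is regular on $\Sym^\ell\Omega_X$, so
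\[ \cS_\ell=H^0\big(\widetilde X,(\Sym^\ell T_{\widetilde X})(\ell E)\big).\]
Let $\PP=\Proj(\Sym T_{\widetilde X})$, with tautological divisor $H$, so that $K_\PP\sim-nH$. We also write $E$ for its pullback to $\PP$, and we set $H'=H+E$. Then $\cS_\ell=H^0(\PP,\ell H')$.

Let $\fb_\ell$ be the base ideal of $|\ell H'|$. It is trivial over $U$, so $f^C\in\fb_1$ for some $C\geq 1$. For a prime divisor $F$ over $\PP$, put $\alpha(F)=\inf_{\ell\geq1}\ord_F(\fb_\ell)/\ell$, and let $A_\PP(F)$ be the usual log discrepancy. We have $\alpha(F)\leq C\ord_F(f)$.

\textbf{Step 2:} With $\epsilon=1/(2Cd)$, every $F$ satisfies
\begin{equation}\label{eq:lct}
A_\PP(F)+n\ord_F(E)\geq(n+2\epsilon)\,\alpha(F).
\end{equation}

Let $t\leq\alpha(F)$ be rational. Define $w(\sigma)=\ord_F(\sigma)-t\ell$ for rational sections $\sigma$ of $\ell H'$, and extend to sums of homogeneous elements by taking the minimum. Let $\tau$ be a local generator of $H$ near the center of $F$, viewed as a function of degree one on $T^*\widetilde X$. Then $w$ is the monomial extension of $\ord_F$ to $\C(\PP)(\tau)$ with $w(\tau)=\ord_F(E)-t$. So $w$ is divisorial, and it is nonnegative on $\cS$ by the choice of $t$.

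The form $\vol$ is nowhere vanishing on $T^*\widetilde X$ and homogeneous of degree $n$. It is therefore the product of $\tau^n\,d\tau/\tau$ with a local generator of $K_\PP$, which gives
\[ A(w)=A_\PP(F)+n(\ord_F(E)-t).\]
By Theorem~\ref{thm:gap}, this is at least $\ord_F(f)/d\geq2\epsilon\,\alpha(F)$. Letting $t\to\alpha(F)$ proves \eqref{eq:lct}.

\textbf{Step 3:} The algebra $\cS$ is finitely generated.

For any graded sequence of ideals $\fb_\bullet$ on a smooth variety, \cite[Section~2, in particular Corollary~2.16]{JM} gives
\[ \lim_{m\to\infty}\ \sup_F\frac{\ord_F(\fb_m)/m}{A_\PP(F)+n\ord_F(E)}=\sup_F\frac{\alpha(F)}{A_\PP(F)+n\ord_F(E)}.\]
So by \eqref{eq:lct} there is a single $m$ such that
\[ A_\PP(F)+n\ord_F(E)>\frac{n+\epsilon}{m}\ord_F(\fb_m)\qquad\text{for all }F.\]
Let $\nu\colon\PP'\to\PP$ be a projective log resolution of $\fb_m$ and $E$ that is an isomorphism over $U$, and write $\fb_m\cO_{\PP'}=\cO(-\Phi)$. The divisor $m\nu^*H'-\Phi$ is globally generated. Choose a general effective $\Q$-divisor $\Gamma$ with small coefficients that is $\Q$-linearly equivalent to it, and set
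\[ B=\frac{n+\epsilon}{m}(\Phi+\Gamma)-n\,\nu^*E-K_{\PP'/\PP}.\]
Then $B$ has simple normal crossing support and coefficients less than one, and $K_{\PP'}+B\sim_\Q\epsilon\,\nu^*H'$. Write $B=B^+-B^-$ as the difference of its positive and negative parts. The pair $(\PP',B^+)$ is klt, and
\[ K_{\PP'}+B^+\sim_\Q\epsilon\,\nu^*H'+B^-\]
is big over $X$. By \cite[Theorem~1.2]{BCHM}, its section ring is finitely generated over $R$. Since $B^-$ lies over $X\smallsetminus U$, the sections of a sufficiently divisible multiple $j(K_{\PP'}+B^+)$ are exactly $\cS_{j\epsilon}$. Thus a Veronese subring of the domain $\cS$ is finitely generated, and hence so is $\cS$.

\textbf{Step 4:} The variety $Y$ is symplectic.

If $h\in R$ and $R_h$ is regular, then $\cS_h=\cO(T^*\Spec(R_h))$. So the preimage of $U$ is $T^*U$. The normal affine variety $Y$ has the same regular functions as this open subset, so the complement has codimension at least two. Hence $\omega$ extends to a symplectic form on the regular locus of $Y$, and $\vol$ trivializes $K_Y$. By Theorem~\ref{thm:gap}, $\vol$ has no pole along any divisor over $Y$. So $Y$ has canonical singularities, and it is a symplectic variety.
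\end{proof}

\section{Intersection cohomology of symplectic varieties}\label{sec:symp}

In this section, $Y$ is an arbitrary symplectic variety of dimension $2n$, with symplectic form $\omega$. We will prove the following two statements together by induction on $n$:
\begin{enumerate}
\item[(a)] $\cH^j(\IO^i_Y)=0$ for $j>i$;
\item[(b)] $\codim\Supp\cH^j(\IO^i_Y)\geq2j+2$ for all $i$ and all $j>0$.
\end{enumerate}

\begin{lemma}\label{lem:slice}
Let $g_1,g_2$ be functions vanishing at $y\in Y$ with $\{g_1,g_2\}(y)\neq0$. After shrinking $Y$ around $y$, the subscheme $Y_2=\{g_1=g_2=0\}$ is a symplectic variety of dimension $2n-2$, the germ of $Y$ at $y$ is analytically the product of $Y_2$ with a smooth surface, and
\[ Y_2\cap\Supp\cH^j(\IO^i_Y)\subseteq\bigcup_{i'\leq i}\Supp\cH^j(\IO^{i'}_{Y_2}).\]
\end{lemma}
\begin{proof}
We may assume that $u=\{g_1,g_2\}$ is a unit. The derivations $\theta_1=u^{-1}\{-,g_2\}$ and $\theta_2=u^{-1}\{g_1,-\}$ satisfy $\theta_i(g_j)=\delta_{ij}$. Embed $Y$ in a smooth variety $V$ and extend $g_1,g_2$ to $V$. Put $V_1=\{g_1=0\}$, $V_2=\{g_1=g_2=0\}$, and $Y_1=Y\cap V_1$.

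The flow of an extension of $\theta_1$ identifies the pair $(V,Y)$ locally analytically with the product of $(V_1,Y_1)$ and a disc. Likewise, $\theta_2$ identifies $(V_1,Y_1)$ with the product of $(V_2,Y_2)$ and a disc. Thus $Y_2$ is normal with rational singularities, and its regular locus lies in that of $Y$. The restriction of $\omega$ to this locus is nondegenerate because $u$ is a unit. So $Y_2$ is a symplectic variety near $y$.

The product structures also show that (H4) applies to $Y_1\subset Y$ and to $Y_2\subset Y_1$. For a complex $C$ with coherent cohomology and a nonzerodivisor $g$, the sheaf $\cH^j(C)/g\cH^j(C)$ embeds in $\cH^j(C\otimes^L\cO/g)$. The inclusion of supports follows from Nakayama's lemma and two applications of (H4).
\end{proof}

The next lemma is the usual uniqueness of intermediate extensions, for coherent complexes; compare \cite{AB}.

\begin{lemma}\label{lem:rigid}
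Suppose that $Y$ satisfies (b). If a morphism $\IO^i_Y\to\IO^{i'}_Y$ is an isomorphism on the regular locus, then it is an isomorphism.
\end{lemma}
\begin{proof}
Suppose that the cone $C$ is nonzero. Let $\zeta$ be a generic point of its support, of codimension $c\geq2$. By (b), we have $\cH^j(\IO^r_Y)_\zeta=0$ for all $r$ whenever $2j\geq c-1$. Hence $\cH^j(C)_\zeta=0$ for $2j\geq c-1$.

By (H2) and local duality, $H^j_\zeta(\IO^r_Y)$ is Matlis dual to $\cH^{c-j}(\IO^{2n-r}_Y)_\zeta$, so it vanishes for $2j\leq c+1$. Hence $H^j_\zeta(C)=0$ for $2j\leq c-1$. But $C_\zeta$ has cohomology of finite length, so $H^j_\zeta(C)=\cH^j(C)_\zeta$. Thus $C_\zeta=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:vanishing}
Every symplectic variety satisfies (a) and (b).
\end{proposition}
\begin{proof}
The case $n=0$ is trivial, so let $n>0$. By Lemma~\ref{lem:slice} and induction, both statements hold near every point at which some bracket is nonzero. By Theorem~\ref{thm:kaledin}, only finitely many points remain. We may thus assume that $Y$ is affine and that (a) and (b) hold on $Y^\circ=Y\smallsetminus\{y\}$ for a closed point $y$.

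First suppose that $j>i$ and $i+j<2n$, so that $i<n$. Let $\mu\colon\widetilde Y\to Y$ be a projective resolution that is an isomorphism over the regular locus. The form $\omega$ extends to $\widetilde Y$, so (H3) gives a morphism
\[ \IO^i_Y\to R\mu_*\Omega^i_{\widetilde Y}\xrightarrow{\ \wedge\,\omega^{n-i}\ }R\mu_*\Omega^{2n-i}_{\widetilde Y}\to\IO^{2n-i}_Y.\]
It is an isomorphism on the regular locus, and hence on $Y^\circ$ by Lemma~\ref{lem:rigid}. Consider the commutative square
\[
\begin{array}{ccc}
H^j(Y,\IO^i_Y)&\longrightarrow&H^j(Y,\IO^{2n-i}_Y)\\
\downarrow&&\downarrow\\
H^j(Y^\circ,\IO^i_Y)&\stackrel{\sim}{\longrightarrow}&H^j(Y^\circ,\IO^{2n-i}_Y).
\end{array}
\]
The upper right group is zero by (H1), since $j+2n-i>2n$. The group $H^j_y(\IO^i_Y)$ is dual to $\cH^{2n-j}(\IO^{2n-i}_Y)_y$, which is zero by (H1), since $i+j<2n$. So the left vertical map is injective. We conclude that $\cH^j(\IO^i_Y)=0$.

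Next suppose that $j\geq i$ and $i+j=2n$, and consider the term $E_1^{i,j}$ of the spectral sequence (H5) at $y$. The differentials leaving it land in total degree $2n+1$, so they vanish by (H1). The differentials arriving at it come from the terms $E_r^{i-r,j+r-1}$ with $r\geq1$, which vanish by the previous paragraph. So $E_1^{i,j}=E_\infty^{i,j}$, and this is zero because $\IH^{2n}_y(Y)=0$. Hence $\cH^j(\IO^i_Y)_y=0$.

Together with (H1), these two cases prove (a). They also show that $\cH^j(\IO^i_Y)_y=0$ for all $i$ when $j\geq n$. So $\{y\}$ can be a component of $\Supp\cH^j(\IO^i_Y)$ only if $2j+2\leq2n$, which proves (b).
\end{proof}

\begin{corollary}\label{cor:stalks}
For $y\in Y$, the group $\IH^m_y(Y)$ is zero for $m$ odd, and is a sum of copies of $\Q(-m/2)$ for $m$ even.
\end{corollary}
\begin{proof}
By (a), the terms $E_1^{i,m-i}$ in (H5) vanish for $i<m/2$. So $\IH^m_y(Y)\otimes\C=F^{\lceil m/2\rceil}$. If a Hodge number $h^{i,j}$ of $\IH^m_y(Y)$ is nonzero, then $i\geq m/2$, and $j\geq m/2$ by Hodge symmetry. Since the weights are at most $m$, we get $i=j=m/2$.
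\end{proof}

To treat ordinary cohomology, we extend this to the constituents of the constant Hodge complex $\Q_Y$.

\begin{proposition}\label{prop:factors}
Every composition factor of each of the mixed Hodge modules $\cH^j(\Q_Y)$ is constructible for the stratification of Theorem~\ref{thm:kaledin} and has Tate stalks.
\end{proposition}
\begin{proof}
By repeated use of Lemma~\ref{lem:slice}, $Y$ is analytically trivial along each stratum. So each composition factor has the form $\IC(\overline\Sigma,\cV)$ for a stratum $\Sigma$ and a simple polarizable variation of Hodge structure $\cV$ on $\Sigma$, and it is constructible for the stratification. We argue by descending induction on $r=\dim\Sigma$.

Fix $y\in\Sigma$, and work in the quotient of the category of mixed Hodge structures by the Tate ones. A composition factor whose support contains $y$ either has support larger than $\overline\Sigma$, and so has Tate stalks by induction, or has support $\overline\Sigma$ and stalk concentrated in degree $-r$. Thus, in the quotient category, $H^m\iota_y^*$ vanishes on all subquotients of the modules $\cH^j(\Q_Y)$ for $m\neq-r$, and $H^{-r}\iota_y^*$ is exact on them. It follows that
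\[ H^{-r}\iota_y^*\cH^j(\Q_Y)\cong H^{j-r}\iota_y^*\Q_Y\cong0\]
in the quotient category. By exactness, the fiber $\cV_y$ is Tate.

So $\cV$ has a single Hodge type, and its polarization is a definite form. Since $\Q_Y=\Z_Y\otimes\Q$, the local system $\cV$ also contains an invariant lattice. Its monodromy is therefore finite. Choose a connected finite \'etale Galois cover $\Sigma'\to\Sigma$ that trivializes it, and let $Y'$ be the normalization of $\overline\Sigma$ in $\Sigma'$. Up to a Tate twist, $\IC(\overline\Sigma,\cV)$ is a direct summand of the direct image of $\IC_{Y'}$.

All strata have even dimension, so $Y'$ is \'etale in codimension one over the normalization of $\overline\Sigma$, which is a symplectic variety. Hence $Y'$ carries a symplectic form on its regular locus and has canonical singularities \cite[Proposition~5.20]{KM}. So $Y'$ is a symplectic variety, and $\IC_{Y'}$ has Tate stalks by Corollary~\ref{cor:stalks}. This completes the induction.
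\end{proof}

\section{Cohomology of Bernstein algebras and direct summands}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $R$ be a normal domain of finite type over $\C$, and let $X=\Spec(R)$. Suppose that some nonzero $f\in R$ with $R_f$ regular has a nonzero Bernstein-Sato polynomial. Then the following hold for every closed point $x\in X$.
\begin{enumerate}
\item $\IH^m_x(X)$ is zero for $m$ odd, and is a sum of copies of $\Q(-m/2)$ for $m$ even.
\item The mixed Hodge structure on $H^m_{\{x\}}(X,\Q)$ is Tate for all $m$.
\end{enumerate}
\end{theorem}
\begin{proof}
After multiplying the functional equation by a polynomial in $s$, we are in the setting of Notation~\ref{not:BS}. By Theorem~\ref{thm:symplectic}, $Y=\Spec(\cS)$ is a symplectic variety of dimension $2n$. Since $\cS_0=R$, the fixed locus of $\C^*$ is a closed embedding $z\colon X\to Y$.

(1) By Lemma~\ref{lem:contraction}, $z^*\IC_Y$ is a direct sum of shifts of pure Hodge modules with strict support. Over $U$ the map $z$ is the zero section of $T^*U$, so $z^*\IC_Y$ restricts to $\Q_U[2n]$. Its summand with support $X$ is therefore $\IC_X[n]$. Taking stalks, $\IH^m_x(X)$ is a direct summand of $\IH^m_{z(x)}(Y)$, and Corollary~\ref{cor:stalks} applies.

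(2) Let $\cM$ be a composition factor of some $\cH^j(\Q_Y)$. The strata of $Y$ are canonical, and hence stable under $\C^*$. So by Proposition~\ref{prop:factors} and Lemma~\ref{lem:contraction}, $z^*\cM$ is a direct sum of shifts of pure Hodge modules with Tate stalks. A polarizable pure Hodge module is isomorphic to a Tate twist of its dual, so $z^*\cM$ also has Tate costalks. The complex $\Q_X=z^*\Q_Y$ is an iterated extension of shifts of such complexes. Hence $H^m_{\{x\}}(X,\Q)=H^m(\iota_x^!\Q_X)$ is Tate.
\end{proof}

\begin{corollary}\label{cor:graded}
In the setting of Theorem~\ref{thm:main}, suppose that $R$ is $\N$-graded with $R_0=\C$, and let $Z=\Proj(R)$. Then $\IH^*(Z)$ vanishes in odd degrees, and both $\IH^*(Z)$ and $H^*(Z,\Q)$ are Tate. If $Z$ is smooth, then $H^j(Z,\Omega^i_Z)=0$ for all $i\neq j$.
\end{corollary}
\begin{proof}
Let $X'$ be the spectrum of a Veronese subring of $R$ that is generated in degree one, with vertex $o$. The map $X\to X'$ is a quotient by a finite group. So $\IC_{X'}$ and $\Q_{X'}$ are direct summands of the direct images of $\IC_X$ and $\Q_X$, and the conclusions of Theorem~\ref{thm:main} hold for $X'$.

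The variety $X'\smallsetminus\{o\}$ is the $\C^*$-bundle of an ample line bundle on $Z$. By hard Lefschetz, for $m\leq\dim Z$ there is an exact sequence
\[ 0\to\IH^{m-2}(Z)(-1)\to\IH^m(Z)\to\IH^m_o(X')\to0.\]
The claim for $\IH^m(Z)$ follows by induction in this range, and by Poincar\'e duality for larger $m$. For smooth $Z$ it is the stated vanishing.

Since $X'$ is contractible and $H^*_{\{o\}}(X',\Q)$ is Tate, so is $H^*(X'\smallsetminus\{o\},\Q)$. The Gysin sequence
\[ H^{m-2}(Z,\Q)(-1)\to H^m(Z,\Q)\to H^m(X'\smallsetminus\{o\},\Q)\]
then shows by induction that $H^m(Z,\Q)$ is Tate.
\end{proof}

\begin{corollary}\label{cor:classes}
Let $R$ be a domain of finite type over $\C$. The conclusions of Theorem~\ref{thm:main}, and of Corollary~\ref{cor:graded} in the graded case, hold if $R$ is a normal Bernstein algebra or a direct summand of a regular ring.
\end{corollary}
\begin{proof}
Choose a nonzero $f\in R$ with $R_f$ regular. If $R$ is a Bernstein algebra, then $f$ has a nonzero Bernstein-Sato polynomial by \cite{AHJNTW}; see also \cite[Section~2]{JL}.

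Suppose that $R$ is a direct summand of a regular ring $S$; then $R$ is normal. By Popescu's theorem \cite{Popescu}, the map $R\to S$ factors through a smooth $\C$-algebra $S'$, and $R$ is again a direct summand of $S'$. We now argue as in \cite{AHN}. On $S'$ there are $P'(s)\in D_{S'}[s]$ and a nonzero $b(s)$ with $P'(j)\cdot f^{j+1}=b(j)f^j$ for all $j\geq1$. Composing $P'(s)$ with the inclusion of $R$ and an $R$-linear retraction gives a functional equation over $R$.
\end{proof}

\begin{remark}
At an isolated singular point, $\IH^m_x(X)$ is the rational cohomology of the link for $m<n$. So Theorem~\ref{thm:main} contains a purely topological obstruction. If the link has a nonzero Betti number in an odd degree less than $n$, then no nonzero function vanishing on the singular locus has a nonzero Bernstein-Sato polynomial. Such a function cannot have a nonzero sandwich Bernstein-Sato polynomial either, since the latter is a multiple of the former \cite[Section~6]{JL}.
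\end{remark}

We finish with two examples that compare this obstruction with the earlier ones.

\begin{example}\label{ex:fano}
Let $Z$ be the blowup of $\PP^3$ along a smooth plane cubic $C$, and let $R=\bigoplus_{j\geq0}H^0(Z,-jK_Z)$. The threefold $Z$ is Fano, so $R$ is Gorenstein and klt. The translations of the complement of the plane of $C$ fix that plane pointwise. Hence $Z$ is an equivariant compactification of $\C^3$, and its tangent bundle is big \cite{Liu}. However, $H^3(Z,\Q)\cong H^1(C,\Q)(-1)$ is nonzero. So $R$ is neither a Bernstein algebra nor a direct summand of a regular ring, and no nonzero element of its homogeneous maximal ideal has a nonzero Bernstein-Sato polynomial. The same conclusions hold for the section ring of every ample line bundle on $Z$.
\end{example}

\begin{example}\label{ex:cubic}
The cone over a smooth cubic surface satisfies both conclusions of Theorem~\ref{thm:main}. By \cite{Mallory1} it has no differential operators of negative degree, so no nonzero homogeneous element of positive degree has a nonzero Bernstein-Sato polynomial. Comparing lowest degree terms gives the same conclusion for every nonzero element vanishing at the vertex. Thus the converse of Theorem~\ref{thm:main} fails.
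\end{example}

\begin{thebibliography}{AHJ$^+$21}

\bibitem[AHJ$^+$21]{AHJNTW} J.~\`Alvarez Montaner, D.~J. Hern\'andez, J.~Jeffries, L.~N\'u\~nez-Betancourt, P.~Teixeira, and E.~E. Witt, \emph{Bernstein's inequality and holonomicity for certain singular rings}, arXiv:2103.02986.

\bibitem[AHN17]{AHN} J.~\`Alvarez Montaner, C.~Huneke, and L.~N\'u\~nez-Betancourt, \emph{$D$-modules, Bernstein-Sato polynomials and $F$-invariants of direct summands}, Adv. Math. \textbf{321} (2017).

\bibitem[AB10]{AB} D.~Arinkin and R.~Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. \textbf{10} (2010).

\bibitem[Bea00]{Beauville} A.~Beauville, \emph{Symplectic singularities}, Invent. Math. \textbf{139} (2000).

\bibitem[BMR08]{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c, and D.~Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. \textbf{167} (2008).

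\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BHJ17]{BHJ} S.~Boucksom, T.~Hisamoto, and M.~Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem[Bou87]{Boutot} J.-F. Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. \textbf{88} (1987).

\bibitem[Bra03]{Braden} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003).

\bibitem[DG14]{DG} V.~Drinfeld and D.~Gaitsgory, \emph{On a theorem of Braden}, Transform. Groups \textbf{19} (2014).

\bibitem[Fie91]{Fieseler} K.-H. Fieseler, \emph{Rational intersection cohomology of projective toric varieties}, J. Reine Angew. Math. \textbf{413} (1991).

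\bibitem[FL25]{FL1} B.~Fu and J.~Liu, \emph{The affine closure of cotangent bundles of horospherical spaces}, arXiv:2502.06383.

\bibitem[FL26]{FL2} B.~Fu and J.~Liu, \emph{Hamiltonian reductions as affine closures of cotangent bundles}, arXiv:2601.03068.

\bibitem[HR74]{HR} M.~Hochster and J.~L. Roberts, \emph{Rings of invariants of reductive groups acting on regular rings are Cohen-Macaulay}, Adv. Math. \textbf{13} (1974).

\bibitem[Hsu26]{Hsu} C.-H. Hsu, \emph{Weyl algebras on Braverman-Kazhdan spaces}, arXiv:2606.01206.

\bibitem[JL24]{JL} J.~Jeffries and D.~Lieberman, \emph{Sandwich Bernstein-Sato polynomials and Bernstein's inequality}, arXiv preprint, March 2024.

\bibitem[JM12]{JM} M.~Jonsson and M.~Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[Kal06]{Kaledin} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006).

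\bibitem[Kas76]{Kashiwara} M.~Kashiwara, \emph{$B$-functions and holonomic systems}, Invent. Math. \textbf{38} (1976).

\bibitem[KS21]{KS} S.~Kebekus and C.~Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[Kim26]{Kim} D.~Kim, \emph{On constructibility of klt type varieties and simple $D$-module}, arXiv:2610.08334.

\bibitem[Kir86]{Kirwan} F.~Kirwan, \emph{Rational intersection cohomology of quotient varieties}, Invent. Math. \textbf{86} (1986).

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Liu23]{Liu} J.~Liu, \emph{On moment map and bigness of tangent bundles of Fano $G$-varieties}, Algebra Number Theory \textbf{17} (2023).

\bibitem[Mal21]{Mallory1} D.~Mallory, \emph{Bigness of the tangent bundle of del Pezzo surfaces and $D$-simplicity}, Algebra Number Theory \textbf{15} (2021).

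\bibitem[Mal22]{Mallory2} D.~Mallory, \emph{Homogeneous coordinate rings as direct summands of regular rings}, arXiv:2206.03621.

\bibitem[Mus13]{Mustata} M.~Musta\c{t}\u{a}, \emph{The non-nef locus in positive characteristic}, in A celebration of algebraic geometry, Clay Math. Proc. \textbf{18}, 2013.

\bibitem[MTW05]{MTW} M.~Musta\c{t}\u{a}, S.~Takagi, and K.-i. Watanabe, \emph{F-thresholds and Bernstein-Sato polynomials}, in European Congress of Mathematics, Eur. Math. Soc., 2005.

\bibitem[Nam01]{Namikawa} Y.~Namikawa, \emph{Extension of 2-forms and symplectic varieties}, J. Reine Angew. Math. \textbf{539} (2001).

\bibitem[Pop86]{Popescu} D.~Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986).

\bibitem[Sai88]{Saito1} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988).

\bibitem[Sai90]{Saito2} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).

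\bibitem[Ser79]{Serre} J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics \textbf{67}, Springer, 1979.

\bibitem[Tig24]{Tighe} B.~Tighe, \emph{Symmetries and vanishing theorems for symplectic varieties}, arXiv:2410.07515.

\bibitem[Xin25]{Xin} Z.~Xin, \emph{Perverse-Hodge complexes for Lagrangian fibrations and symplectic resolutions}, arXiv:2503.14890.

\bibitem[Zhu22]{Zhuang} Z.~Zhuang, \emph{Direct summands of klt singularities}, arXiv:2208.12418.

\end{thebibliography}

\end{document}
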